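# Two clocks and two parameters suffice for undecidability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that reachability is undecidable for parametric timed automata with two clocks. This settles a problem left open by Alur, Henzinger and Vardi in 1993. Two integer parameters suffice, which is optimal in discrete time. We also prove undecidability for the simple programs of Ibarra et al., for parametric one-counter automata with inequality tests, and for quadratic word equations with length constraints. All of these follow from one theorem: multiplication is existentially definable from addition and the relation "one can walk from $s$ to $t$ with steps $\pm a,\pm b,\pm c$ without leaving $[0,n)$".

## 1. Introduction

### The problems

A *parametric timed automaton* (PTA) [1] is a finite automaton with clocks that start at 0 and grow at rate 1. Each edge resets some clocks and has a guard, which is a conjunction of comparisons of a clock with a natural number or a parameter. A clock is *parametric* if it is compared with some parameter. Time is *discrete* if delays are integers and *dense* if they are real. *Reachability* asks whether an accepting location can be reached for some values of the parameters.

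A *parametric one-counter automaton* has one counter in $\mathbb N$, initially 0. It can add or subtract a constant or a parameter, and it can compare the counter with a constant or a parameter. Reachability is defined in the same way.

A *simple program* [13] has read-only inputs $x_1,\dots,x_k\in\mathbb N$ and one register in $\mathbb Z$, initially 0. It can add $\pm1$ or $\pm x_i$ to the register, branch on whether the register is negative, zero or positive, and accept or reject. *Emptiness* asks whether no input is accepted.

### Best previous results

For PTA with integer parameters, the following was known.

- Reachability is decidable with one parametric clock and undecidable with three (Alur, Henzinger and Vardi [1]).
- With three clocks, one parameter suffices for undecidability (Beneš, Bezděk, Larsen and Srba [4]).
- With two parametric clocks and **one** parameter, the discrete-time problem is decidable (Bundala and Ouaknine [7]) and EXPSPACE-complete (Göller and Hilaire [11]).

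For rational parameters, Miller [17] proved undecidability with one parametric and three non-parametric clocks. See [2] for a survey.

The general two-clock problem remained open. So did emptiness of simple programs, which it subsumes [1, 7].

For one-counter automata, reachability is decidable with parametric updates and zero tests [12], and with constant updates and parametric tests [6]. The combination of parametric updates and parametric inequality tests was open. Blondin, Leys, Mazowiecki, Offtermatt and Pérez [5] introduced parametric continuous one-counter automata as a decidable approximation of this problem.

### New results

**Theorem 1.** *Reachability is undecidable for PTA with two clocks in total and two parameters, in each of the following settings.*

(a) *The parameters range over $\mathbb N$, and time is discrete or dense.*

(b) *The parameters range over the nonnegative rationals or reals, and time is dense. In this case the parameters may be restricted to $[0,1]$, and only one clock needs to be parametric.*

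*The automata use only the constants 0 and 1, and have a single maximal run for each valuation.*

This completes the classification for integer parameters in discrete time. With $m\ge1$ parametric clocks and $n\ge1$ parameters, reachability is decidable if and only if $m=1$ or $(m,n)=(2,1)$.

**Theorem 2.**

(a) *Every recursively enumerable relation on $\mathbb N$ is, effectively, a projection of the set accepted by a deterministic simple program that halts on all inputs.*

(b) *Emptiness is undecidable for deterministic simple programs with two inputs. Reachability is undecidable for parametric one-counter automata with two parameters.*

**Theorem 3.** *It is undecidable whether a word equation over $\{0,1\}$ has a solution whose lengths satisfy a given system of linear equations. This holds even if every variable occurs exactly once on each side of the equation.*

Theorem 3 settles the quadratic case (at most two occurrences of each variable) left open by Lin and Majumdar [14]. Undecidability for general word equations with length constraints is due to the recent preprint [19]. The result stated in its abstract does not restrict occurrences. I have not been able to compare with its full text, and nothing here depends on it.

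### Method and credit

With one step size, connectivity of walks in an interval amounts to divisibility. The existential theory of addition and divisibility is decidable [15].

With three step sizes, connectivity and an edge count can certify that the graph of steps is a forest. Forests obey the subtractive algorithm of Arnoux and Rauzy [3], which also governs words with three periods [8] and the Rauzy gasket [10]. Our main step shows that finitely many linear transforms of the forest condition together force the step sizes into finitely many Tribonacci sequences.

This yields a definable set of exponential growth. We obtain multiplication from it by a synchronisation argument in the spirit of Denef [9] and Pheidas [18]. Gödel's $\beta$-function trick then packs all parameters into two.

Apart from textbook facts, the proofs use only the Davis–Putnam–Robinson–Matiyasevich (DPRM) theorem [16]: every recursively enumerable $R\subseteq\mathbb N^k$ is, effectively, of the form $\{\mathbf x:\exists \mathbf y\in\mathbb N^m\ f(\mathbf x,\mathbf y)=0\}$ for an integer polynomial $f$.

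## 2. The definability theorem

For integers $n\ge0$ and $a,b,c\ge1$, let $\Gamma(n;a,b,c)$ be the multigraph on $\{0,\dots,n-1\}$ with three families of edges:
$$\{i,i+a\},\qquad \{i,i+b\},\qquad \{i,i+c\}.$$
An edge is present whenever both its ends are vertices. Two parallel edges count as a cycle.

Call $(n,a,b,c,s,t)\in\mathbb N^6$ *admissible* if $1\le a,b,c\le n$ and $s,t<n$. Define two relations.

- $C^+$ consists of the admissible tuples for which $s$ and $t$ are connected in $\Gamma(n;a,b,c)$.
- $C^-$ consists of the tuples in $C^+$ for which $\Gamma(n;a,b,c)$ is a forest.

A *formula* is built with $\wedge,\vee,\exists$ from linear equations with integer coefficients and atoms $C(\cdot)$, where $C$ is a 6-ary relation symbol. Variables range over $\mathbb N$. Inequalities, and linear expressions as arguments of $C$, are abbreviations that use extra variables. A formula is *conjunctive* if it has no $\vee$.

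A formula *robustly defines* a relation if it defines that relation both when $C=C^+$ and when $C=C^-$. Since there are no negations, it then defines the same relation for every $C$ with $C^-\subseteq C\subseteq C^+$.

**Theorem 4.** *Every recursively enumerable relation is, effectively, robustly defined by a conjunctive formula.*

Sections 3–5 prove Theorem 4. Sections 6–8 deduce Theorems 1–3.

## 3. Forests

For $w=(a,b,c)$, put
$$Tw=(c,\ a+c,\ b+c),\qquad \Sigma(w)=a+b+c .$$
Thus $\Sigma(Tw)=\Sigma(w)+2c$.

**Lemma 5.** *Let $w=(a,b,c)\in\mathbb N_{>0}^3$ and $n\ge0$.*

(a) *$\Gamma(n+c;Tw)$ is a forest if and only if $\Gamma(n;w)$ is a forest.*

(b) *If $\Gamma(n;w)$ is a forest, then $n\le a+b$.*

*Proof.* (a) In $\Gamma(n+c;Tw)$, replace each edge $\{i,i+a+c\}$ of the second family, where $0\le i<n-a$, by $\{i,i+a\}$. This preserves the components, because the first family contains $\{i+a,i+a+c\}$. Likewise replace each edge $\{i,i+b+c\}$ of the third family by $\{i,i+b\}$. The numbers of vertices, edges and components are unchanged. So the new graph is a forest exactly when the old one is.

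In the new graph, a vertex $j\ge n$ lies on at most one edge, namely $\{j-c,j\}$. Deleting these vertices destroys no cycle, and leaves $\Gamma(n;w)$.

(b) Suppose $n>a+b$. If $a\ne b$, then $0,a,a+b,b$ form a cycle. If $a=b$, there are parallel edges. ∎

Let $N(w)$ be the largest $n$ for which $\Gamma(n;w)$ is a forest. It exists by (b), since the empty graph is a forest. Define the *defect*
$$\operatorname{def}(w)=\Sigma(w)-2N(w).$$
Lemma 5 gives $N(Tw)=N(w)+c$ and $N(w)\le a+b$. Hence, for $w\in\mathbb N_{>0}^3$,
$$\operatorname{def}(Tw)=\operatorname{def}(w),\qquad \operatorname{def}(w)\ge c-a-b. \tag{1}$$

For an integer $d\ge1$, let $F_d$ be the set of $w=(a,b,c)\in\mathbb N_{>0}^3$ for which there is an integer $n\ge a,b,c$ such that $\Sigma(w)=2n+d$ and $\Gamma(n;w)$ is a forest. Then
$$w\in F_d\ \Longrightarrow\ \operatorname{def}(w)\le d. \tag{2}$$

**Lemma 6.** *For each fixed $d\ge1$, the set $F_d$ is robustly definable.*

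*Proof.* Suppose $1\le a,b,c\le n$ and $a+b+c=2n+d$. The graph has $3n-(a+b+c)=n-d$ edges. So it has at least $d$ components, with equality exactly when it is a forest.

Use existential variables $n,r_1,\dots,r_d$, and let $R(v)$ abbreviate $\bigvee_{j=1}^d C(n,a,b,c,v,r_j)$. The formula asserts the linear conditions above, the inequalities $r_j<n$, and
$$R(0)\wedge R(n-a)\wedge R(n-b)\wedge R(n-c)\wedge\bigwedge_{j=1}^d\bigl(r_j=n-1\ \vee\ R(r_j+1)\bigr). \tag{3}$$

If $w\in F_d$, choose one $r_j$ in each component. The formula then holds for $C^-$, and hence for $C^+$.

Conversely, suppose the formula holds for $C^+$. Let $U$ be the union of the components of $r_1,\dots,r_d$. Then $0\in U$. Let $i\in U$ with $i<n-1$, and take a walk from $i$ to some $r_j$.

- If the walk avoids $n-1$, translate it by 1. This connects $i+1$ to $r_j+1$, which lies in $U$ by (3).
- Otherwise, the vertex just before its first visit to $n-1$ is $n-1-v$ for some $v\in\{a,b,c\}$. Translate the part of the walk up to that vertex by 1. This connects $i+1$ to $n-v$, which lies in $U$ by (3).

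So $i+1\in U$ in both cases, and $U$ contains every vertex. The graph therefore has at most $d$ components and is a forest. ∎

## 4. A definable set of exponential growth

The polynomial $X^3-X^2-X-1$ is irreducible over $\mathbb Q$. It has one real root $\tau\in(1,2)$ and two nonreal roots $\sigma,\bar\sigma$, with $|\sigma|^2=1/\tau<1$. For $w=(a,b,c)\in\mathbb R^3$, put
$$\ell(w)=a+b\tau+c\tau^2,\qquad \ell'(w)=a+b\sigma+c\sigma^2 .$$
The three roots are distinct, so $(\ell,\ell'):\mathbb R^3\to\mathbb R\times\mathbb C$ is an isomorphism of real vector spaces. Directly from the definition of $T$,
$$\ell(Tw)=\tau\,\ell(w),\qquad \ell'(Tw)=\sigma\,\ell'(w).$$

We use $\ell$ to identify $\mathbb Q^3$ with the field $\mathbb Q(\tau)$, and $\mathbb Z^3$ with the ring $\mathbb Z[\tau]$. This lets us multiply rational vectors. Under this identification:

- $T$ is multiplication by $\tau$, which is a unit of $\mathbb Z[\tau]$;
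- multiplication by a fixed $\alpha\in\mathbb Z^3$ is given by an integer matrix;
- $\ell'$ is a field embedding of $\mathbb Q(\tau)$ in $\mathbb C$.

Let $v\in\mathbb R^3$ satisfy $\ell(v)=1$ and $\ell'(v)=0$. Then $Tv=\tau v$, so $v$ is a positive multiple of $(1,\,1+1/\tau,\,\tau)$. Each coordinate of $v$ is therefore positive and less than $\Sigma(v)/2$. For every fixed $w$,
$$T^kw=\ell(w)\,\tau^k v+o(1)\qquad(k\to\infty). \tag{4}$$

**Lemma 7.** *If $\alpha\in\mathbb Z^3$ and $\ell(\alpha)>0$, there is $d\ge1$ such that $T^k\alpha\in F_d$ for all large $k$.*

*Proof.* By (4), $T^{k_0}\alpha\in\mathbb N_{>0}^3$ for some $k_0$. Put $d=\Sigma(T^{k_0}\alpha)$. Start from the empty forest $\Gamma(0;T^{k_0}\alpha)$ and apply Lemma 5(a) repeatedly. For every $k\ge k_0$, this gives $n_k$ such that $\Gamma(n_k;T^k\alpha)$ is a forest and $\Sigma(T^k\alpha)=2n_k+d$.

Each coordinate of $v$ is less than $\Sigma(v)/2$. So by (4), each coordinate of $T^k\alpha$ is at most $n_k$ once $k$ is large. ∎

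Consider the open cone
$$H=\{(a,b,c)\in\mathbb R^3: a>0,\ b>0,\ c>2(a+b)\}.$$
By (1), an integer point of $H$ has defect greater than $c/2$. So for each $d$, only finitely many integer points of $H$ have defect at most $d$.

**Lemma 8.** *There are $\alpha_1,\dots,\alpha_m\in\mathbb Z^3$ with $\ell(\alpha_i)>0$ and the following property. For every $w\in\mathbb N_{>0}^3$, there are an index $i$, an integer $k\ge0$ and a point $h\in H\cap\mathbb Z^3$ with $\alpha_iw=T^kh$.*

*Proof.* On the half-space $\ell>0$, define $\zeta(w)=\ell'(w)/\ell(w)$. This map is continuous, open and onto $\mathbb C$, and its fibres are the rays from the origin. It is multiplicative on rational vectors.

Thus $\Omega=\zeta(H)$ is a nonempty open set, and $\zeta(w)\in\Omega$ implies $w\in H$. Moreover, the values $\zeta(\alpha)$ with $\alpha\in\mathbb Z^3$ and $\ell(\alpha)>0$ are dense in $\mathbb C$.

For such an $\alpha$, let
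$$O_\alpha=\{z\in\mathbb C:\zeta(\alpha)z\in\Omega\}.$$
These sets are open, and by density they cover $\mathbb C\setminus\{0\}$. Put $\theta=|\sigma|/\tau\in(0,1)$. By compactness, finitely many of them, $O_{\alpha_1},\dots,O_{\alpha_m}$, cover the annulus $\theta\le|z|\le1$.

Let $w\in\mathbb N_{>0}^3$. We have $\zeta(w)\neq0$ because $\ell'$ is a field embedding. We have $|\zeta(w)|\le1$ by the triangle inequality. Each application of $T^{-1}$ divides $|\zeta|$ by $\theta$. So for some $k\ge0$, the number $\zeta(T^{-k}w)$ lies in the annulus, and hence in some $O_{\alpha_i}$.

The integer vector $h=\alpha_i\cdot T^{-k}w$ has $\ell(h)>0$ and $\zeta(h)\in\Omega$. Hence $h\in H$, and $T^kh=\alpha_iw$. ∎

Call $S\subseteq\mathbb N_{>0}$ *lacunary* if there is an integer $K\ge1$ such that $s'/s\ge1+1/K$ for all $s<s'$ in $S$.

**Proposition 9.** *Some infinite lacunary set is robustly definable.*

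*Proof.* Take $\alpha_1,\dots,\alpha_m$ from Lemma 8. For each $\alpha_i$, take $d_i$ from Lemma 7. Let
$$W=\{w\in\mathbb N_{>0}^3:\ \alpha_iw\in F_{d_i}\text{ for all }i\}.$$
This set is robustly definable by Lemma 6. It is infinite, because by (4) and Lemma 7 it contains $\tau^k=T^k(1,0,0)$ for all large $k$.

Let $w\in W$, and write $\alpha_iw=T^kh$ as in Lemma 8. By (1) and (2),
$$\operatorname{def}(h)=\operatorname{def}(\alpha_iw)\le d_i .$$
So $h$ belongs to a finite set that does not depend on $w$. Since $w=T^k(h/\alpha_i)$, there is a finite set $B\subset\mathbb Q^3$, on which $\ell$ is positive, such that
$$W\subseteq\{T^k\beta:\ k\ge0,\ \beta\in B\}.$$

List $W$ as $w_1,w_2,\dots$ in increasing order of $\ell$. The numbers $\log\ell(w_j)$ are distinct and lie in finitely many cosets of $(\log\tau)\mathbb Z$. Hence there is $\kappa>1$ with $\ell(w_{j+1})/\ell(w_j)\ge\kappa$ for all $j$.

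Let $a_j$ be the first coordinate of $w_j$. By (4) and the finiteness of $B$, the ratio $a_j/\ell(w_j)$ tends to the first coordinate of $v$, which is positive. Thus $\liminf a_{j+1}/a_j\ge\kappa$. So the robustly definable set $\{a_j:j\ge1\}$ is infinite and lacunary. ∎

## 5. Multiplication: proof of Theorem 4

Write the formula of Proposition 9 as a finite disjunction of conjunctive formulas. One disjunct $\psi(s)$ defines an infinite set for $C^-$, and hence also for $C^+$. Both sets lie inside the lacunary set of Proposition 9, so they are lacunary with the same constant $K$.

The formula $\psi$ and the integer $K$ are fixed once and for all, so their choice does not affect effectivity.

Now fix either interpretation $C\in\{C^-,C^+\}$, and let $S$ be the set that $\psi$ defines. We construct a conjunctive formula for multiplication. The formula depends only on $\psi$ and $K$, so it is a robust definition.

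**Step 1: divisibility.** For $g\ge1$,
$$g\mid y\iff C(y+g,\ g,\ y+g,\ y+g,\ 0,\ y).$$
Indeed, this graph has only edges of length $g$, and is a disjoint union of paths.

**Step 2: the relation "$g\ge1$ and $y\in gS$".** For $g\ge1$, the graph $\Gamma(gn;ga,gb,gc)$ consists of $g$ disjoint copies of $\Gamma(n;a,b,c)$, one for each residue modulo $g$. Therefore $C(g\mathbf x)\iff C(\mathbf x)$ for all $\mathbf x\in\mathbb N^6$.

Expand all abbreviations in $\psi(y)$, so that the arguments of $C$ are variables. Multiply the constant term of every linear equation by $g$. The equations remain linear, with $g$ as a new variable. Finally, require that $g\ge1$ and that $g$ divides every variable of $\psi(y)$, free or bound. Dividing all these variables by $g$ shows that the resulting conjunctive formula expresses $y\in gS$.

**Step 3: multiplication by an element of $S$.** For $g\ge1$ and $s\in S$, we claim that
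$$y=gs\iff y\in gS\ \wedge\ s\le y\ \wedge\ Ky+s\in(Kg+1)S. \tag{5}$$
The forward implication is immediate. Conversely, write $y=gs'$ and $Ky+s=(Kg+1)s''$ with $s',s''\in S$. Then $0<s/s'\le g$, so
$$\frac K{K+1}\ <\ \frac{s''}{s'}=\frac{Kg+s/s'}{Kg+1}\ <\ \frac{K+1}K .$$
Lacunarity forces $s''=s'$. This gives $s=s'$ and proves (5).

**Step 4: multiplication.** For $a,b\ge1$, we claim that
$$c=ab\iff\exists s_1,s\in S:\quad b\le s_1\ \wedge\ as_1+c<s\ \wedge\ (s+a)\mid(bs+c).$$
The products $as_1$ and $bs$ are expressible by (5). If $c=ab$, suitable $s_1,s$ exist because $S$ is infinite. Conversely, $bs+c\equiv c-ab\pmod{s+a}$, and the inequalities give $|c-ab|<s$. Hence $c=ab$.

The identity $(a+1)(b+1)=ab+a+b+1$ extends the definition to all $a,b\in\mathbb N$.

Every polynomial equation over $\mathbb N$ can be written, with extra variables, as a conjunction of linear equations and equations $c=ab$. Theorem 4 now follows from DPRM. ∎

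## 6. Simple programs

We define a relation between $C^-$ and $C^+$ that can be checked deterministically. It uses the usual Euler tour of a tree.

Given $n,a,b,c$, put $(v_0,\dots,v_5)=(a,b,c,-a,-b,-c)$. A *port* is a pair $(i,j)$ with $0\le i<n$ and $j\in\mathbb Z/6\mathbb Z$. Define permutations of the ports by
$$\iota(i,j)=\begin{cases}(i+v_j,\ j+3)&\text{if }0\le i+v_j<n,\\ (i,j)&\text{otherwise,}\end{cases}\qquad \rho(i,j)=(i,j+1),\qquad \Phi=\rho\circ\iota .$$
Let $\mathrm{Tour}$ be the set of admissible tuples $(n,a,b,c,s,t)$ for which $(s,0)$ and $(t,0)$ lie on the same cycle of $\Phi$.

**Lemma 10.** $C^-\subseteq\mathrm{Tour}\subseteq C^+$.

*Proof.* The map $\Phi$ either keeps the vertex $i$ fixed or moves it along an edge. This gives the second inclusion.

For the first, note that $\rho$ has one cycle per vertex, and that $\iota$ is a product of disjoint transpositions, one per edge. Suppose the graph is a forest, and insert its edges one at a time. Each new edge joins two different components. Composing a permutation with a transposition of points in two different cycles merges those cycles. By induction, each cycle of $\Phi$ consists of all the ports of one component. ∎

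**Proof of Theorem 2(a).** Take the conjunctive formula from Theorem 4 and interpret $C$ as $\mathrm{Tour}$. By Lemma 10, it still defines the given relation. Make all its variables, free and bound, inputs of the program. The program checks the conjuncts in turn, with the register equal to 0 between checks.

A simple program can compare its register with any fixed integer linear expression in the inputs. It subtracts the expression, tests the sign, and adds the expression back. This handles linear equations and admissibility.

To check a $\mathrm{Tour}$ atom, store the port $(i,j)$ with $i$ in the register and $j$ in the finite control. Start at $(s,0)$ and repeat the following.

1. If the port is $(t,0)$, subtract $t$ and go to the next conjunct.
2. Otherwise apply $\Phi$, and reject if the new port is $(s,0)$.

The loop terminates because $\Phi$ permutes a finite set. ∎

In particular, emptiness of deterministic simple programs is undecidable.

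## 7. Two parameters and two clocks

A *timer machine* has a finite deterministic control, with an accepting and a rejecting state. It runs with three positive real numbers $u,q,p$ and stores a *phase* $z\in[0,p)$, initially 0.

Every non-halting state $s$ has a duration $\delta\in\{u,q\}$ and three successors $s_<,s_=,s_>$. A *$\delta$-step* compares $z+\delta$ with $p$, and the *outcome* $<$, $=$ or $>$ selects the successor.

- If the outcome is $<$, the new phase is $z+\delta$.
- Otherwise the step *wraps*, and the new phase is $z+\delta-p$. If this number is at least $p$, the machine blocks.

Scaling $u,q,p$ by a common positive factor does not affect acceptance.

**Proposition 11.** *From a deterministic simple program $\Pi$ one can compute a timer machine $M$ with the following properties.*

(i) *If $M$ accepts for some positive reals $u,q,p$, then $\Pi$ accepts some input.*

(ii) *If $\Pi$ accepts some input, then $M$ accepts for $u=1$ and some integers $1\le q<p$.*

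*Proof.* Throughout, "require" means that $M$ rejects otherwise.

**Prologue.** The machine starts as follows.

1. Make $u$-steps until one wraps, and require the outcome $=$.
2. Make a $q$-step and require $<$. Then make $u$-steps until one wraps, and require $=$.
3. Make a $q$-step.

The prologue succeeds exactly when $p/u$ and $q/u$ are integers and $q<p$. After scaling, we may therefore assume that $u=1$ and that $q<p$ are positive integers. The phase is now $q$. We regard $r=z-q$ as a virtual register.

**Jumps.** Let $\Pi$ have $k$ inputs, and put $J=2k+2$. For $1\le j\le J$, let
$$m_j=1+(j+3)q>4q .$$
Let $t_j$ be the integer with $t_j\equiv-p\pmod{m_j}$ and $-m_j/2<t_j\le m_j/2$.

A *$j$-block* is one $u$-step followed by $j+3$ $q$-steps, so its total duration is $m_j$. The subroutine $\mathrm{Jump}_j$ executes $j$-blocks until it has completed a block that contains a wrap. It requires that this block contains exactly one wrap, and that the wrap occurs in one of its last two steps. It then reports a sign:

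| Position of the wrap | Final phase $z'$ | Report |
|---|---|---|
| last step | $0\le z'<q$ | negative |
| second-to-last step, outcome $=$ | $z'=q$ | zero |
| second-to-last step, outcome $>$ | $q<z'<2q$ | positive |

Suppose $\mathrm{Jump}_j$ starts at a phase $z\in[0,2q]$. We claim the following.

**(A)** If it succeeds, then $z'=z+t_j\in[0,2q)$, and the report is the sign of $z'-q$.

**(B)** If $p\ge m_j$ and $z+t_j\in[0,2q)$, then it succeeds.

For (A), suppose $h$ blocks were executed. There was exactly one wrap, so $z'=z+hm_j-p$. By the table, $|z'-z|\le2q<m_j/2$. Hence $z'-z=t_j$, and the table shows that the report is correct.

For (B), let $h\ge1$ be least with $z+hm_j\ge p$. The numbers $z+hm_j-p$ and $z+t_j$ both lie in $[0,m_j)$ and are congruent modulo $m_j$, so they are equal. Thus
$$z+hm_j-2q<p\le z+hm_j<2p .$$
So there is exactly one wrap, and it occurs in one of the last two steps of block $h$.

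**Calibration.** Starting from $r=0$, the machine makes these checks.

1. Make a $u$-step and require $<$. Then run $\mathrm{Jump}_2$ and require "zero".
2. For each $i=0,\dots,k$, run $\mathrm{Jump}_{2i+1}$ and require "zero" or "positive". Then run $\mathrm{Jump}_{2i+2}$ and require "zero".

By (A), success implies $t_2=-1$ and $t_{2i+1}=-t_{2i+2}\ge0$ for all $i$. In particular $t_1=1$. At the end, $r=0$ again.

**Simulation.** The machine now simulates $\Pi$ on the inputs $x_i=t_{2i+1}$, for $1\le i\le k$. It implements $+1$ and $-1$ by $\mathrm{Jump}_1$ and $\mathrm{Jump}_2$. It implements $+x_i$ and $-x_i$ by $\mathrm{Jump}_{2i+1}$ and $\mathrm{Jump}_{2i+2}$. It keeps the last reported sign in its control and uses it for branching.

By (A), the simulation is exact as long as no jump rejects. This proves (i).

For (ii), take an accepted input $(x_1,\dots,x_k)$. Choose a multiple $q$ of $J!$ that exceeds 1, every $x_i$, and the absolute value of every register value in the accepting run.

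The numbers $m_1,\dots,m_J$ are pairwise coprime. Indeed, a prime dividing $m_j$ and $m_{j'}$, with $j\ne j'$, divides $(j-j')q$. It then divides $q$, which contradicts $m_j\equiv1\pmod q$.

By the Chinese remainder theorem, there is $p\ge m_J$ for which
$$(t_1,\dots,t_J)=(1,-1,x_1,-x_1,\dots,x_k,-x_k).$$
For these $p$ and $q$ the prologue succeeds. All values of $r$ needed in the calibration and the simulation satisfy $|r|<q$. By (B), every jump succeeds, and so $M$ accepts. ∎

**Proof of Theorem 1.** We translate $M$ into a PTA with clocks $x$ and $y$. An initial edge to the start state of $M$ has the guard
$$x=0\ \wedge\ x<p\ \wedge\ y<u\ \wedge\ y<q,$$
which checks that $u,q,p$ are positive.

For each non-halting state $s$ of duration $\delta$, add an auxiliary location $s'$ and four edges:

| Edge | Guard | Clocks reset |
|---|---|---|
| $s\to s_<$ | $y=\delta\ \wedge\ x<p$ | $y$ |
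| $s\to s_=$ | $y=\delta\ \wedge\ x=p$ | $x,y$ |
| $s\to s'$ | $x=p\ \wedge\ y<\delta$ | $x$ |
| $s'\to s_>$ | $y=\delta\ \wedge\ x<p$ | $y$ |

Suppose $s$ is entered with $y=0$ and $x=z\in[0,p)$. Exactly one of the first three edges can be taken, according to whether $z+\delta$ is less than, equal to or greater than $p$. It can be taken at exactly one instant. In the third case, the fourth edge can follow exactly when $z+\delta-p<p$.

So, unless $M$ blocks, the correct successor is entered with $y=0$ and with $x$ equal to the new phase. The PTA therefore has a single maximal run, and it accepts exactly when $M$ does.

For (a), replace $u$ by the constant 1 and let $p,q$ be the parameters. All delays are then integers, so discrete and dense time agree. By Proposition 11, reachability holds if and only if $\Pi$ accepts some input.

For (b), replace $p$ by the constant 1 and let $u,q$ be the parameters. Only $y$ is now parametric. An accepting integer triple $(1,q,p)$ with $q<p$ scales to $(1/p,\ q/p,\ 1)$, whose entries are rationals in $[0,1]$. So Proposition 11 gives the same equivalence. ∎

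Some definitions, such as that of [11], allow only one comparison per edge. This makes no difference to undecidability. Test the first equality of the guard and reset that clock. Then make the remaining comparisons and resets, and finally test that the first clock is still 0.

**Proof of Theorem 2(b).** Put $u=1$ and keep the phase of $M$ in the register or counter. First check that $p,q>0$. To simulate a step, add 1 or $q$ and compare with $p$. After a wrap, subtract $p$ and require the result to be less than $p$. Both a deterministic simple program and a parametric one-counter automaton can do this. Now apply Proposition 11. ∎

Over the integers, a strict comparison can be simulated by a non-strict one and updates $\pm1$. So Theorem 2(b) also holds with only the tests $\le$ and $\ge$ used in [5].

## 8. Word equations: proof of Theorem 3

We express $\mathrm{Tour}(n,a,b,c,s,t)$ by word equations and linear length constraints. Admissibility is a linear condition, and we impose it directly.

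For $j=0,1,2$, take word variables $A_j,B_j,P_j,Q_j$ with
$$|B_j|=|P_j|=v_j,\qquad |A_j|=|Q_j|=n-v_j .$$
Take four more variables $E,E',G,G'$ with
$$|E|=s,\quad |E'|=n-1-s,\quad |G|=t,\quad |G'|=n-1-t .$$
For $j=0,1,2$, abbreviate
$$X_j=A_jB_j,\qquad X_{j+3}=P_jQ_j,\qquad Y_j=Q_jB_j,\qquad Y_{j+3}=P_jA_j .$$
Consider the system
$$Y_j=X_{j+1}\ \ (0\le j\le4),\qquad Y_5=E\,0\,E',\qquad E\,1\,E'=G\,1\,G',\qquad G\,0\,G'=X_0. \tag{6}$$
Every variable occurs exactly once among the left sides and exactly once among the right sides. Every side has length $n$.

**Claim.** System (6) has a solution with these lengths if and only if $\mathrm{Tour}(n,a,b,c,s,t)$ holds.

Choosing the words $A_j,B_j,P_j,Q_j$ is the same as choosing a function $f$ from ports to $\{0,1\}$, where $f(i,j)$ is the letter of $X_j$ at position $i$, counted from 0. The letter of $Y_j$ at position $i$ is then
$$f(\iota(i,j))=f(\Phi^{-1}(i,j+1)).$$
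So (6) implies that, for every port $e$,
$$f(e)-f(\Phi^{-1}e)=\mathbf 1_{e=(s,0)}-\mathbf 1_{e=(t,0)}. \tag{7}$$
Sum (7) over the cycle of $(s,0)$. The left side sums to zero, so $(t,0)$ lies on that cycle.

Conversely, let $h\ge0$ be least with $\Phi^h(s,0)=(t,0)$. Let $f$ be the indicator function of $\{\Phi^i(s,0):0\le i<h\}$. Then (7) holds, which gives the first five equations of (6).

- If $s\ne t$, then (7) says that $X_0$ arises from $Y_5$ by changing position $s$ from 0 to 1 and position $t$ from 1 to 0. So the last three equations can be solved.
- If $s=t$, then $f=0$, and words consisting of zeros solve them.

This proves the claim.

Now take a conjunctive formula from Theorem 4 for an undecidable recursively enumerable set. Interpret $C$ as $\mathrm{Tour}$, and fix the free variable by a linear equation. Replace each $\mathrm{Tour}$ atom by a copy of (6) and its length constraints, in fresh word variables. Write all inequalities as equations with slack variables. Represent each numerical variable by the length of a fresh word variable $Z$, and add the equation $Z=Z$.

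The length constraints force the two sides of each word equation to have equal length. We may therefore concatenate all the left sides, and all the right sides, into one equivalent equation. Every variable occurs exactly once on each side of it. ∎
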